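\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\title[Prime values of shifted norm forms]
{A Density Version of Dirichlet's Theorem and Prime Values of Shifted Norm Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every number field $K$ there are infinitely many primes $p$ such that $p-1$ is the norm of an algebraic integer of $K$. This follows from a density version of Dirichlet's theorem: if a set $\cP$ of primes has positive relative lower density and there is no congruence obstruction, then $an+b$ is prime for infinitely many $n$ whose prime factors all lie in $\cP$.
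\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is an old problem to find primes that differ by a fixed amount from a value of a norm form. Hooley showed in 1957, under the generalized Riemann hypothesis, that infinitely many primes have the form $x^2+y^2+1$ \cite{Hooley}. The hypothesis was removed by Linnik's dispersion method \cite{Linnik,Bredikhin}, and Iwaniec treated general binary quadratic forms \cite{Iwaniec}. These proofs depend on the degree being two. For a Galois field of degree $d$, asking that $p-1$ be a norm is a sieve problem of dimension $1-1/d$, and the classical methods stop at dimension $1/2$.

The primes that are norms from a given field have positive density, so the problem has a natural density version. For a set $\cP$ of primes, put
\[
 \underline d(\cP)=\liminf_{x\to\infty}\frac{|\cP\cap[1,x]|}{\pi(x)},
\]
and let $\langle\cP\rangle$ be the set of positive integers, including $1$, whose prime factors all lie in $\cP$. One asks whether Dirichlet's theorem on the primes $an+b$ survives when $n$ is confined to $\langle\cP\rangle$.

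The factorization of shifted primes has recently become much better understood. OpenAI \cite{OAIgraphs} proved that $p-1$ is $p^\varepsilon$-smooth for infinitely many primes $p$. The proof uses weighted dilation graphs, which go back to the work of Tao \cite{Tao}, Helfgott and Radziwi\l\l{} \cite{HR}, and Pilatte \cite{Pilatte}. The weight placed on $p-1$ in \cite{OAIgraphs} has a long factor running over all rough integers, so it does not confine the prime factors to a prescribed set. It is also now known that $\mu(p-1)=1$ infinitely often \cite{OAIeven}. Walsh \cite{Walsh} has applied dilation graphs to shifted convolutions of divisor functions. The preprint \cite{Shifted} studies multiplicative functions at shifted primes, among them the indicator of the sums of two squares. We know of no earlier result that covers every norm form, or an arbitrary set of primes of positive density.

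There is one obvious necessary condition.

\begin{definition}
Let $a\geq1$ and $b\neq0$ be integers. The polynomial $an+b$ is \emph{admissible for $\cP$} if for every $q\geq1$ there is $n\in\langle\cP\rangle$ with $(an+b,q)=1$.
\end{definition}

Our main result is that this condition is sufficient, however small the density.

\begin{theorem}\label{t:main}
Suppose that $\underline d(\cP)>0$ and that $an+b$ is admissible for $\cP$. Then $an+b$ is prime for infinitely many $n\in\langle\cP\rangle$. More precisely, for each $\varepsilon>0$ there are arbitrarily large $x$ for which at least
\begin{equation}\label{e:count}
 x\exp\bigl(-(\log\log x)^3\bigr)
\end{equation}
such integers $n\leq x$ have no prime factor above $x^\varepsilon$.
\end{theorem}

Nothing is assumed about the distribution of $\cP$ in residue classes. For example, $2n-1$ is admissible for every $\cP$, as one sees by taking $n=1$. Hence $(p+1)/2\in\langle\cP\rangle$ for infinitely many primes $p$ whenever $\underline d(\cP)>0$.

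We pass to a sequence of $x$ only to avoid exceptional zeros. If one uses the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions from \cite{OAIqrh}, our proof gives \eqref{e:count} for all large $x$. We do not use that result, and we do not expect \eqref{e:count} to be the true order of magnitude.

Theorem~\ref{t:main} settles the problem for norm forms.

\begin{theorem}\label{t:norm}
Let $\omega_1,\dots,\omega_d$ be algebraic integers forming a basis of a number field $K$ over $\mathbb Q$, and put
\[
 \mathbf N(\mathbf x)=N_{K/\mathbb Q}(x_1\omega_1+\dots+x_d\omega_d).
\]
Let $a,b$ be nonzero integers such that $a\mathbf N$ takes a positive value and $a\mathbf N+b$ has no fixed prime divisor on $\Z^d$. Then $a\mathbf N+b$ takes infinitely many prime values on $\Z^d$. In particular, this holds for $\mathbf N+1$ and for $\mathbf N-1$.
\end{theorem}

Thus, for instance, $x^3+2y^3+4z^3-6xyz+1$ represents infinitely many primes.

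\subsection{Overview of the proof}

We put a weight $w$ on $\langle\cP\rangle$ and evaluate $\sum w(n)\Lambda(an+b)$ by Vaughan's identity. In the Type I sums, the possible biases of $\cP$ in residue classes are controlled by the large sieve for primes. An average over finitely many multipliers from $\langle\cP\rangle$ then gives a positive main term.

For the Type II sums we follow the plan of \cite{OAIgraphs}. The weight has prime factors on a geometric sequence of logarithmic scales, so it can be split at any prescribed size. Cauchy--Schwarz and a determinant identity then lead to correlations
\begin{equation}\label{e:intro}
 \sum_{uy-vqz=h}f(y)g(z),
\end{equation}
where $u$ and $v$ are products of very small primes and $q$ is a product of two larger ones. Three further ideas come from \cite{OAIgraphs}. One dilates the equation by many very small primes. The choice of the primes omitted from the dilation supplies randomness in a count of closed walks. Finally, products of primes that carry no divisibility condition control the minor arcs.

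The new ingredient is a direct proof of cancellation in \eqref{e:intro}, given in Proposition~\ref{p:corr}. It replaces the transference theorem and the comparison kernels of \cite{OAIgraphs}. After dilation, \eqref{e:intro} is a bilinear form in an averaging operator $S_h$. Two applications of Cauchy--Schwarz bound it in terms of
\[
 \sum_q\sum_{x\equiv0\ (q)}|S_{hq}^*A_q(x)|^2,
\]
where $A_q$ is built from $f$. In this expression the condition $q\mid x$ can be replaced by the weight $1/q$. The proof is a centered trace computation in the manner of \cite{HR,Pilatte}. It is short because a walk can return to a prescribed class modulo a prime factor of $q$ by at most one of its many possible steps. What remains is an average over shifts, which we treat by the circle method and an argument of Matom\"aki and Radziwi\l\l{} \cite{MR}.

\subsection{Organization of the paper}

Section~\ref{s:prelim} fixes the parameters and lists the classical estimates that we use. Section~\ref{s:comb} contains the count of closed walks, and Section~\ref{s:arith} describes $\langle\cP\rangle$ in residue classes. Section~\ref{s:main} defines the weight and deduces Theorems~\ref{t:main} and~\ref{t:norm} from a Type I and a Type II estimate. The correlation estimate is proved in Section~\ref{s:corr}, and the two estimates for the weight in Section~\ref{s:weight}. Section~\ref{s:example} shows that admissibility cannot be tested one prime at a time.

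\section{Preliminaries}\label{s:prelim}

We write $e(t)=e^{2\pi it}$, $\tau$ for the divisor function, $*$ for multiplicative convolution, and $\|\cdot\|$ for the $\ell^2$ norm or the corresponding operator norm. We use freely the bounds $\sum_{n\leq y}\tau(n)^j\ll_j y(\log 2y)^{2^j-1}$. Implied constants may depend on $\cP$ and on all other fixed data.

Fix $\cP$ with $\underline d(\cP)>0$. There is a constant $C_0$ such that the sets
\[
 \cP(y)=\cP\cap(y,C_0y]
\]
satisfy $|\cP(y)|\asymp y/\log y$ for all large $y$. Let $X$ be large, and put $L=\log X$, $\ell=\log L$, and
\[
 H=L^{1/50},\qquad I=\lfloor\ell^2\rfloor,\qquad J=\lfloor H^{1/2}\rfloor,\qquad
 \Gamma=\binom JI,\qquad Q=e^{H^2},\qquad N=\lfloor e^{H^3}\rfloor .
\]
Let $W$ be the product of the primes in $\cP(H)$, and let $\cW_j$ be the set of divisors of $W$ with exactly $j$ prime factors. Then
\begin{equation}\label{e:sizes}
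 W=e^{O(H)},\qquad \log\Gamma\asymp\ell^3,\qquad \max\cW_J\leq e^H .
\end{equation}

We use four standard estimates. For them see, in order, \cite[Theorem~9.1]{IK}, \cite[Chapter~13]{IK}, \cite[Chapter~V]{Titchmarsh}, and \cite[Th\'eor\`eme~8]{Bombieri}.

\begin{theorem}\label{t:standard}
Let $y\geq2$.
\begin{enumerate}
\item[(i)] For $T\geq1$, one has $\int_{-T}^T|\sum_{n\leq y}a_nn^{it}|^2\,dt\ll(T+y)\sum|a_n|^2$.
\item[(ii)] If $\xi$ is within $d^{-2}$ of a reduced fraction with denominator $d\leq y^2$, and $|a_m|,|b_n|\leq1$, then
\[
 \sum_{m,n\leq y}a_mb_ne(\xi mn)\ll y^2\Bigl(\frac1y+\frac1d+\frac d{y^2}\Bigr)^{1/2}\log y .
\]
\item[(iii)] For each $C$ there is $c>0$ such that $\sum_{n\leq y}n^{it}\ll y/(1+|t|)+y^{1-c}$ for $|t|\leq y^C$.
\item[(iv)] If $a_p$ is supported on the primes in $(y,C_0y]$, then
\[
 \sum_{q\leq y^{1/4}}\ \sideset{}{^*}\sum_{\chi\bmod q}\Bigl|\sum_pa_p\chi(p)\Bigr|^2\ll\frac y{\log y}\sum_p|a_p|^2,
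\]
where the star restricts the sum to primitive characters.
\end{enumerate}
\end{theorem}

Call $X$ \emph{regular} if no Dirichlet $L$-function of a real character of modulus at most $\exp(L^{1/10})$ has a real zero exceeding $1-L^{-3/4}$.

\begin{lemma}\label{l:mobius}
There are arbitrarily large regular $X$. Fix $\theta>0$, let $X$ be regular, and let $X^\theta\leq M\leq X^2$. If $P\subseteq[1,M]$ is an arithmetic progression of difference at most $\exp(L^{1/10})$, then
\[
 \sum_{m\in P}\mu(m)m^{it}\ll M\exp(-L^{1/5})\qquad(|t|\leq X^{11}).
\]
\end{lemma}

\begin{proof}
Suppose that a large $X$ fails to be regular because of a primitive character of conductor $d$. Then $d$ is large, since $L(1,\chi)\neq0$ for each fixed $\chi$. Define $X'<X$ by $\exp((\log X')^{1/10})=d-1$. If $X'$ were not regular, two distinct primitive real characters of conductor at most $d$ would have real zeros above $1-(\log(d-1))^{-15/2}$. This contradicts the Landau--Page theorem \cite[Chapter~5]{IK}. So $X'$ is regular.

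Apart from real zeros of real characters, an $L$-function of modulus $d$ has no zero $\sigma+it$ with $|t|\leq T$, $T\geq10$, and
\[
 \sigma\geq1-\frac{c}{\log d+(\log T)^{2/3}(\log\log T)^{1/3}};
\]
see \cite{Khale} and \cite[Chapter~5]{IK}. For regular $X$ and $d\leq\exp(L^{1/10})$ there are therefore no zeros in the region $\sigma>1-L^{-3/4}$, $|t|\leq X^{13}$. In this region $L(s,\chi)\ll L$ away from the pole, by the Vinogradov--Korobov bound for the Hurwitz zeta function \cite{Ford}. The Borel--Carath\'eodory theorem gives $1/L(s,\chi)\ll L^{O(1)}$ for $\sigma\geq1-\frac12L^{-3/4}$ and $|t|\leq X^{12}$. For principal $\chi$ one applies it to $(1-1/s)L(s,\chi)$. Perron's formula now gives
\[
 \sum_{m\leq y}\mu(m)\chi(m)m^{it}\ll ML^{O(1)}\exp(-\tfrac12\theta L^{1/4})\qquad(y\leq M).
\]
To finish, remove from the terms of $P$ their common factor with its difference, and expand in characters.
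\end{proof}

The next lemma is a form of the usual passage from additive to multiplicative frequencies.

\begin{lemma}\label{l:mellin}
Let $a_n$ be supported on $[y,Cy]$, and let $\delta y\geq1$. Then
\[
 \int_{-\delta}^{\delta}\Bigl|\sum a_ne(n\xi)\Bigr|^2d\xi
 \ll_C\frac1y\int_{\mathbb R}\Bigl|\sum a_nn^{it}\Bigr|^2\frac{dt}{1+(t/\delta y)^2}.
\]
\end{lemma}

\begin{proof}
By duality the left side equals $|\sum a_n\varphi(n)|^2$ for a smooth $\varphi$ with $\int|\varphi|^2=1$ and $\int|\varphi'|^2\ll\delta^2$. Let $\psi$ be a fixed smooth function, compactly supported in $(0,\infty)$ and equal to $1$ on $[1,C]$. Put $\Psi(s)=\varphi(e^s)\psi(e^s/y)$. Then
\[
 \int|\Psi|^2+(\delta y)^{-2}\int|\Psi'|^2\ll1/y .
\]
Write $\varphi(n)=\Psi(\log n)$ by Fourier inversion, and apply Cauchy--Schwarz and Plancherel.
\end{proof}

\section{Combinatorics}\label{s:comb}

\subsection{The dilation graph}

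Let $\cV$ be the set of integers $x$ with $(x,W)\in\cW_J$. Functions on $\cV$ are extended by zero. Each $x\in\cV$ has exactly $\Gamma$ divisors in $\cW_{J-I}$, and the letter $D$ always denotes an element of $\cW_{J-I}$. Fix a function $\omega$ on $\cW_I\times\cW_I$ with $|\omega|\leq1$. For $h\neq0$ and $x\in\cV$, define
\[
 S_hF(x)=\frac1\Gamma\sum_{\substack{D\mid x\\ x+hD\in\cV}}
 \omega\Bigl(\frac{(x+hD,W)}D,\frac{(x,W)}D\Bigr)F(x+hD).
\]
The absolute row and column sums are at most $1$, so $\|S_h\|\leq1$. If $(q,W)=1$, multiplication by $q$ preserves $(x,W)$. Hence
\begin{equation}\label{e:dilate}
 (S_{hq}F)(qx)=S_h[F(q\,\cdot)](x),\qquad (S_{hq}^*F)(qx)=S_h^*[F(q\,\cdot)](x).
\end{equation}

Let $\cQ_1\subseteq\cP(Q)$ and $\cQ_2\subseteq\cP(C_0Q)$ be arbitrary, and put
\begin{equation}\label{e:Q}
 \cQ=\{q_1q_2:q_1\in\cQ_1,\ q_2\in\cQ_2\}.
\end{equation}
We call the elements of $\cQ$ \emph{labels}. For large $X$ we have $|\cQ_i|\leq Q$ and $\sum_{p\in\cQ_i}1/p\leq1$. Given $F$ and $h$, set
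\begin{equation}\label{e:A}
 \Phi=S_hF,\qquad
 A_q(x)=\sum_{\substack{r\in\cQ,\ r\mid x\\ (r,q)=1}}\Phi(x/r),\qquad
 A(x)=\sum_{r\in\cQ,\ r\mid x}\Phi(x/r).
\end{equation}

\subsection{Removing a divisibility condition}

\begin{lemma}\label{l:walk}
Let $0<|h|\leq e^H$ and $X\leq X_0\leq X^3$. Let $F$ be supported on $\cV\cap[1,X_0]$, with $|F|\leq\tau$ and $\|F\|^2\leq\mathsf M$, where $\mathsf M\geq e^{-H}X_0$. Then
\[
 \sum_{q\in\cQ}\sum_x\Bigl(\one_{q\mid x}-\frac1q\Bigr)|S_{hq}^*A_q(x)|^2\ll L\,\Gamma^{-1/4}Q^2\mathsf M .
\]
\end{lemma}

\begin{proof}
\emph{The matrix.}
Let $\Omega$ be the set of pairs $(x,r)\in\cV\times\cQ$ with $r\mid x$, and put $\widetilde F(x,r)=F(x/r)$. Then $\|\widetilde F\|^2\leq Q^2\mathsf M$. By \eqref{e:dilate}, $\Phi(x/r)$ is a weighted average of the values $\widetilde F(x+hrD,r)$. Expanding the square, we write the sum in the lemma as $\langle Z\widetilde F,\widetilde F\rangle$ for a Hermitian matrix $Z$ indexed by $\Omega$.

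The entry of $Z$ at $(x_0,r)$, $(x_4,r')$ is a sum over the labels $q$ coprime to $rr'$ and over the paths in $\cV$ given by
\begin{equation}\label{e:path}
 x_1=x_0-hrD_1,\quad x_2=x_1+hqD_2,\quad x_3=x_2-hqD_3,\quad x_4=x_3+hr'D_4,
\end{equation}
with $D_i\mid x_{i-1}$. Each term is $\Gamma^{-4}(\one_{q\mid x_1}-1/q)$ times a factor of modulus at most $1$. That factor depends only on the $D_i$ and on the $x_i$ modulo $W$. The condition $r'\mid x_4$ is equivalent to $r'\mid x_3$. We say that $q$ is \emph{tested} at $x_1$ and that $r'$ is tested at $x_3$. Note that $|x_4-x_0|\leq N$.

Let $Z_n$ be obtained from $Z$ by keeping only the rows with $n<x_0\leq n+N$. Let $n$ be uniformly distributed on the integers in $(-N,C_0^3Q^2X_0]$, and put $k=2\lceil H^3\rceil$. We claim that
\begin{equation}\label{e:moment}
 \bigl(\EE\|Z_n\|^k\bigr)^{1/k}\ll k^4\Gamma^{-1/4}.
\end{equation}

\emph{Closed walks.}
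We have $\|Z_n\|^k\leq\operatorname{tr}(Z_nZ_n^*)^{k/2}$. This trace is a sum over closed walks made of $k$ paths \eqref{e:path}. A walk is specified by its initial offset $x_0-n\in[1,N]$, its $4k$ divisors $D$, and its labels
\[
 r_0,\ q^{(1)},\ r_1,\ q^{(2)},\ \dots,\ q^{(k)},\ r_k .
\]
Consecutive labels are coprime, and $r_0$ is tested at the initial point. There are at most $N^{k+2}$ specifications. The contribution of each is a function of $n$ that is bounded by $1$ and has period at most $N^k$. With a total error $O(N^{2k+2}/X)$, we may therefore treat the residues of $n$ modulo $W$ and modulo the primes of $\cQ_1\cup\cQ_2$ as independent and uniform. Since $N^{2k+2}\Gamma^k=\exp(O(H^6))$, this error is negligible in \eqref{e:moment}. Fix $n$ modulo $W$.

Suppose that neither prime factor of some $q^{(i)}$ divides another label in the list. Then the walk has expectation zero, because of the centered factor belonging to $q^{(i)}$. In every other walk, at least $k$ occurrences of primes belong to primes that occur more than once. At least $k/2$ occurrences are then not first occurrences. Call a label \emph{old} if it shares a prime with an earlier label. We have shown that only walks with at least $k/4$ old labels contribute.

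\emph{Counting the remaining walks.}
We take absolute values and drop the requirement that the walk be closed. Bound $|\one_{q\mid x}-1/q|$ by $\one_{q\mid x}+1/q$, and choose one of the two terms for each $q^{(i)}$. There are $2^k$ choices. Call a label \emph{active} if it now carries a divisibility condition. The labels $r_i$ are always active. Also fix the set of positions of the old labels, in at most $2^{2k}$ ways.

Apart from the factor $\Gamma^{-4k}$, the expectation of a walk is now a product of charges, one for each occurrence of a prime $p$. The charge is $1/p$ if the label is inactive, or if this is the first active occurrence of $p$. A later active occurrence has charge $1$ if its test point is congruent modulo $p$ to that of the first active occurrence, and charge $0$ otherwise.

Consider a label other than $r_0$, with all earlier choices fixed. It is tested at $x-hr^-D$, where $r^-$ is the preceding label, the offset $x-n$ is known, and $D$ is one of the $\Gamma$ divisors of $(x,W)$ in $\cW_{J-I}$. In each $\cQ_i$, the new primes have total charge at most $1$, and there are at most $2k$ primes already seen. So the sum of the charges over this label, averaged over $D$, is at most $(2k+1)^2$.

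Now let the label be old, and let $p$ be a prime factor of it that has been seen before. Then $p\nmid hr^-$. The $\Gamma$ choices of $D$ are distinct modulo $p$, because their cofactors $(x,W)/D$ are distinct positive integers below $Q<p$. So either the charge of $p$ is $1/p<1/\Gamma$, or it vanishes for all but at most one $D$. For an old label, the sum averaged over $D$ is therefore at most $2(2k+1)^2/\Gamma$.

The averages over the other divisors $D$, and the sum over $r_0$, are each at most $1$. Summing from the last choice back to the first, we bound the total by
\[
 N\,8^k\bigl(2(2k+1)^2\bigr)^{2k}\,\Gamma^{-k/4}.
\]
Since $N^{1/k}\ll1$, this proves \eqref{e:moment}.

\emph{Conclusion.}
Let $a_n$ be the sum of $|\widetilde F(x,r)|^2$ over $n-N<x\leq n+2N$. Each relevant row of $Z$ is kept for exactly $N$ values of $n$. By H\"older's inequality,
\[
 |\langle Z\widetilde F,\widetilde F\rangle|\ll\frac{Q^2X_0}N\,\EE\bigl(\|Z_n\|a_n\bigr)
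 \leq\frac{Q^2X_0}N\bigl(\EE\|Z_n\|^k\bigr)^{1/k}(\EE a_n)^{1-2/k}(\EE a_n^2)^{1/k}.
\]
Here $\EE a_n\ll N\mathsf M/X_0$, and $N\mathsf M/X_0\geq1$. Also $\EE a_n^2\ll N^3$, since $\sum_r|\widetilde F(x,r)|^2\leq\tau(x)^3$. The lemma follows from \eqref{e:moment} and $k^4\ll L$.
\end{proof}

\section{Arithmetic: residue classes of $\langle\cP\rangle$}\label{s:arith}

Let $G_q$ be the subgroup of $(\Z/q\Z)^\times$ generated by the classes that contain infinitely many primes of $\cP$.

\begin{lemma}\label{l:group}
There is an even integer $m_0$ such that, whenever $m_0\mid q$, the group $G_q$ contains every reduced class that is $1$ modulo $m_0$.
\end{lemma}

\begin{proof}
By the prime number theorem in progressions, $G_q$ has index at most $1/\underline d(\cP)$. Among the even moduli, choose $m_0$ for which this index is largest. If $m_0\mid q$, then $G_q$ lies in the preimage of $G_{m_0}$, and that preimage has the same index as $G_{m_0}$. By maximality, $G_q$ is the whole preimage.
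\end{proof}

We shall reduce to the case
\begin{equation}\label{e:normal}
 (a+b,\,bm_0)=1 .
\end{equation}
This implies that $(a,b)=1$ and that $ab$ is even. For an integer $z_0>\max(3,|b|,m_0)$, put
\[
 \Theta(r)=\prod_{\substack{p\leq z_0\\ p\nmid ab}}\frac{p-1}{p-2}\,\one_{p\nmid r}.
\]

\begin{lemma}\label{l:local}
Assume \eqref{e:normal}. There is a finite set $\mathcal C\subseteq\langle\cP\rangle$ such that
\[
 \frac1{|\mathcal C|}\sum_{c\in\mathcal C}\Theta(acn+b)\geq\frac1{m_0}
\]
for every $n\in\langle\cP\rangle$ whose prime factors are all sufficiently large. Moreover, each $c\in\mathcal C$ has only prime factors above $z_0$ and satisfies $\sum_{p\mid c}1/p\leq1/2$.
\end{lemma}

\begin{proof}
Take $q=z_0!$. Each class of $G_q$ is a product of generators, and each generator contains arbitrarily large primes of $\cP$. So we can choose a set $\mathcal C$ of representatives for $G_q$ with the last two properties. For $n$ as in the statement we have $n\in G_q$, and hence $cn$ is uniformly distributed on $G_q$.

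By Lemma~\ref{l:group}, the reduced classes $t\equiv1\pmod{m_0}$ form a proportion at least $1/m_0$ of $G_q$. On these classes the factors of $\Theta(at+b)$ with $p\mid m_0$ are at least $1$, by \eqref{e:normal}. The other factors are independent and have mean $1$.
\end{proof}

\section{The weight and the main theorems}\label{s:main}

\subsection{The weight}

We may assume that $1/\varepsilon$ is an integer and is at least $2$. Put
\[
 E=\exp(\ell^{9/4}),\qquad \Delta=\exp(\ell^{5/2}),\qquad R=X^{\varepsilon/10}.
\]
Thus $L=E^{o(1)}$, $E=\Delta^{o(1)}$, and $\Delta=\Gamma^{o(1)}$.

Let $y_1,\dots,y_\nu$ consist of $1/\varepsilon$ copies of $X^\varepsilon$, followed by those of $X^{\varepsilon/2},X^{\varepsilon/4},\dots$ that are at least $L$. Then $\nu\ll\ell$, and $\Pi=y_1\cdots y_\nu$ lies between $X^{1+\varepsilon}L^{-2}$ and $X^{1+\varepsilon}$. A greedy choice shows that
\begin{equation}\label{e:split}
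 \text{for every $y\in[1,\Pi]$, some subproduct of the $y_i$ lies in $[yL^{-2},y]$.}
\end{equation}

Let $w(n)$ be the number of representations
\[
 n=u\,q_1q_2\,p_1\cdots p_\nu,\qquad
 u\in\cW_I,\quad q_1\in\cP(Q),\quad q_2\in\cP(C_0Q),\quad p_i\in\cP(y_i).
\]
This weight is supported on $\langle\cP\rangle$. With $n_0=H^IQ^2\Pi$, we have
\begin{equation}\label{e:w}
 w\leq E,\qquad \operatorname{supp}w\subseteq[n_0,En_0],\qquad \sum_nw(n)\geq n_0/E .
\end{equation}
Indeed, $w\leq(\nu+2)!$, and $n/n_0\leq C_0^{I+\nu+3}$ on the support. The last bound follows from $|\cP(y_i)|\gg y_i/L$ and
\[
 |\cW_I|\geq\bigl(|\cP(H)|/I\bigr)^I\geq H^I\exp\bigl(-O(\ell^2\log\ell)\bigr).
\]

\subsection{Analytic inputs}

For $r>R$, Vaughan's identity gives
\[
 \Lambda(r)\one_{(r,W)=1}=\Lambda^\sharp(r)+\Lambda^\flat(r),
\]
where
\begin{align*}
 \Lambda^\sharp(r)&=\one_{(r,W)=1}\Bigl(\sum_{\substack{d\mid r\\ d\leq R}}\mu(d)\log\frac rd
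   -\sum_{\substack{dl\mid r\\ d,l\leq R}}\mu(d)\Lambda(l)\Bigr),\\
 \Lambda^\flat(r)&=\sum_{\substack{ml=r,\ m,l>R\\ (ml,W)=1}}\mu(m)\gamma(l),
 \qquad \gamma(l)=\sum_{j\mid l,\ j>R}\Lambda(j)\leq\log l .
\end{align*}
The next two lemmas are proved in Section~\ref{s:weight}.

\begin{lemma}[Type I estimate]\label{l:I}
Assume \eqref{e:normal} and fix $z_0$. Let $n'\leq X^2$ have only prime factors above $z_0$, with $\sum_{p\mid n'}1/p\leq1$. Let $p_1,p_2$ be independent and uniform in $\cP(X^\varepsilon)$, and put $r=an'p_1p_2+b$. Then, uniformly in $n'$ as $X\to\infty$,
\[
 \EE\,\Lambda^\sharp(r)\geq\EE\,\Theta(r)-C_1/z_0-o(1),
\]
where $C_1$ depends only on $\cP$, $a$, $b$ and $\varepsilon$.
\end{lemma}

\begin{lemma}[Type II estimate]\label{l:II}
Fix coprime integers $a\geq1$ and $b\neq0$. For large regular $X$,
\[
 \sum_nw(n)\Lambda^\flat(an+b)\ll n_0\Delta^{-1/3}.
\]
\end{lemma}

\subsection{Proof of the main theorems}

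\begin{proof}[Proof of Theorem~\ref{t:main}]
By admissibility there is $n_1\in\langle\cP\rangle$ with $(an_1+b,bm_0)=1$. We replace $a$ by $an_1$, so that \eqref{e:normal} holds. This is the only use of admissibility. Fix $z_0>2C_1m_0$, and take $\mathcal C$ from Lemma~\ref{l:local}.

Let $X$ be large and regular. Every $n$ in the support of $w$ has $O(\ell^2)$ prime factors, all exceeding $H$. So Lemma~\ref{l:local} applies to $n$, and Lemma~\ref{l:I} applies to $n'=cn/(p_1p_2)$ for each $c\in\mathcal C$. Together they give
\[
 \frac1{|\mathcal C|}\sum_{c\in\mathcal C}\sum_nw(n)\Lambda^\sharp(acn+b)
 \geq\Bigl(\frac1{2m_0}-o(1)\Bigr)\sum_nw(n).
\]
By Lemma~\ref{l:II}, applied with $ac$ in place of $a$, the corresponding sum with $\Lambda^\flat$ is $o(n_0/E)$. Hence, for some $c\in\mathcal C$,
\[
 \sum_nw(n)\Lambda(acn+b)\gg n_0/E .
\]
Higher prime powers contribute at most $n_0^{1/2+o(1)}$. By \eqref{e:w}, $acn+b$ is prime for at least $n_0E^{-3}$ integers $n$ in the support of $w$.

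Put $x=E^2X^{1+\varepsilon}H^{\ell^2}Q^2$. The integers $n_1cn$ lie in $\langle\cP\rangle\cap[1,x]$ and have no prime factor above $C_0X^\varepsilon\leq x^\varepsilon$. There are at least $xE^{-6}$ of them, which exceeds \eqref{e:count}. By Lemma~\ref{l:mobius}, $x$ can be arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:norm}]
Let $\mathfrak M=\Z\omega_1+\dots+\Z\omega_d$, and choose an integer $j\geq1$ with $j\mathcal O_K\subseteq\mathfrak M$. Let $\cP$ be the set of primes of the form $N_{K/\mathbb Q}(\pi)$ with $\pi\in1+j\mathcal O_K$. A positive proportion of the prime ideals lie in the principal narrow ray class modulo $j$ \cite[Chapter~7]{Narkiewicz}, and almost all prime ideals have degree one. Hence $\underline d(\cP)>0$. Let $m_0$ be given by Lemma~\ref{l:group}.

By the Chinese remainder theorem, $a\mathbf N+b$ is coprime to $bm_0$ on some coset of $bm_0\Z^d$. This coset meets the nonempty open cone $a\mathbf N>0$, say at $\mathbf x_0$. Then $a'=a\mathbf N(\mathbf x_0)$ is positive, and the pair $a',b$ satisfies \eqref{e:normal}. By the preceding proof, $a'n+b$ is prime for infinitely many $n\in\langle\cP\rangle$. Each such $n$ is the norm of an element of $1+j\mathcal O_K$, and multiplication by that element maps $\mathfrak M$ into itself. So $a'n$ is a value of $a\mathbf N$ on $\Z^d$.
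\end{proof}

\section{The correlation estimate}\label{s:corr}

In this section $\theta>0$ is fixed and $X$ is large and regular. Let $M,B\geq X^\theta$, and suppose that $Y=MB$ lies in $[X,X^2]$. Let $\alpha$ be the restriction of $\mu$ to the integers coprime to $W$ in an arithmetic progression contained in $[1,M]$, of difference at most $N$. Let $\beta$ be supported on the integers in $[1,B]$ coprime to $W$, with $|\beta|\leq1$. Put $f=\alpha*\beta$.

\begin{proposition}\label{p:corr}
Let $g$ be supported on the integers in $[1,Y/Q^2]$ coprime to $W$, with $|g|\leq\tau$. Let $0<|h|\leq e^H$, and let $\cQ$ be any set of the form \eqref{e:Q}. Then
\[
 \sum_{u,v\in\cW_I}\Bigl|\sum_{q\in\cQ}\ \sum_{uy-vqz=h}f(y)g(z)\Bigr|\ll H^IY\,\Gamma^{-1/20}.
\]
\end{proposition}

We lift $f$ and $g$ to $\cV$. For positive $x\in\cV$, put
\[
 F(x)=f\bigl(x/(x,W)\bigr),\qquad G(x)=g\bigl(x/(x,W)\bigr),
\]
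and let both functions vanish elsewhere. Write
\[
 \rho=|\cP(H)|,\qquad X_0=e^HY,\qquad \mathsf M=\binom\rho JYL^4 .
\]
Then $F$ is supported on $[1,X_0]$, $|F|\leq\tau$, and
\begin{equation}\label{e:FG}
 \|F\|^2\leq\mathsf M,\qquad \|G\|^2\leq\mathsf M/Q^2,\qquad Y\leq\mathsf M\leq X_0 .
\end{equation}
We use the notation \eqref{e:A}. The weight $\omega$ will be chosen later, and our estimates are uniform in it.

A nonzero integer of size at most $X^4$ has at most $L$ prime factors above $Q$. So if $\varphi$ is supported on $0<|x|\leq X^3$, and $\mathcal S$ is a subset of $\cQ$ or of $\cQ_2$, Cauchy--Schwarz gives
\begin{equation}\label{e:conv}
 \|\one_{\mathcal S}*\varphi\|^2\leq L^2|\mathcal S|\,\|\varphi\|^2 .
\end{equation}
In particular, $\|A\|^2\leq L^2Q^2\mathsf M$.

\subsection{A sparse mean value}

\begin{lemma}\label{l:sparse}
There is $\eta=\eta(\theta)\in(0,1)$ with the following property. If $P$ is an arithmetic progression of difference at most $N$, and $\cT\subseteq[-X^3,X^3]$ has measure at most $X^\eta$, then
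\[
 \int_{\cT}\Bigl|\sum_{y\in P}f(y)y^{it}\Bigr|^2dt\ll Y^2\exp(-L^{1/6}).
\]
\end{lemma}

\begin{proof}
For an integer $1\leq y\leq X^2$ and $y_0\in\Z+\frac12$ with $1<y_0\leq2X^2$, we have
\[
 \one_{y\leq y_0}=\frac1\pi\int_{-X^{10}}^{X^{10}}y^{i\xi}\,\frac{\sin(\xi\log y_0)}\xi\,d\xi+O(X^{-7}).
\]
The kernel has $L^1$ norm $O(L)$. We use this formula to remove the endpoints of $P$, and we split both variables of the convolution into residue classes. At the cost of a factor $N^{O(1)}$, it remains to bound
\[
 \int_{\cT+\xi}\Bigl|\sum_{m\in P'}\mu(m)m^{it}\Bigr|^2\Bigl|\sum_{n\leq B}\beta'(n)n^{it}\Bigr|^2dt .
\]
Here $|\xi|\leq X^{10}$, $|\beta'|\leq1$, and $P'\subseteq[1,M]$ is a progression of difference at most $N^2W$. The first sum is $O(M\exp(-L^{1/5}))$ by Lemma~\ref{l:mobius}. By duality, Schur's test and Theorem~\ref{t:standard}(iii),
\[
 \int_{\cT+\xi}\Bigl|\sum_{n\leq B}\beta'(n)n^{it}\Bigr|^2dt
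 \leq B\sup_{t'\in\cT}\int_{\cT}\Bigl|\sum_{n\leq B}n^{i(t-t')}\Bigr|dt
 \ll B\bigl(BL+X^\eta B^{1-c}\bigr),
\]
where $c=c(\theta)>0$. This is $O(B^2L)$ when $\eta\leq c\theta$. The lemma follows, since $\log N\leq L^{3/50}$.
\end{proof}

\subsection{Averages over shifts}

\begin{lemma}\label{l:shift}
There is $c>0$ such that, for $0<|j|\leq e^{2H}$ and every set $\cQ'$ of the form \eqref{e:Q},
\[
 \Bigl\|\sum_{q\in\cQ'}\frac1qA(\cdot+jq)\Bigr\|^2\ll Q^{2-c}X_0 .
\]
\end{lemma}

\begin{proof}
Recall that $A=\one_{\cQ_1}*\one_{\cQ_2}*\Phi$. The part of $\Phi$ on $x\leq X_0/N$ has squared norm $O(X_0L^3/N)$, so it is negligible by \eqref{e:conv}. The rest splits into $O(L)$ dyadic pieces. We may thus replace $\Phi$ by its restriction to $(U,2U]$, where $X_0/N\leq U\leq2X_0$. By Parseval's identity, we must bound
\[
 \int_0^1\Bigl|\sum_xA(x)e(x\xi)\Bigr|^2\,|\lambda(\xi)|^2\,d\xi,
 \qquad \lambda(\xi)=\sum_{q\in\cQ'}\frac{e(jq\xi)}q .
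\]
Put $\sigma=\eta/10$ and $V=Q^{\sigma/10}$.

\emph{Minor arcs.}
By Dirichlet's theorem, $j\xi$ is within $V/(dQ^2)$ of a reduced fraction with denominator $d\leq Q^2/V$. If $d>V$, Theorem~\ref{t:standard}(ii) gives $\lambda(\xi)\ll LV^{-1/2}$. These $\xi$ contribute $O(L^4Q^2X_0/V)$.

\emph{Major arcs.}
Since $|j|\leq V$, every other $\xi$ is within $V/Q^2$ of one of at most $V^4$ fractions with denominator $d\leq V^2$. Here we use $|\lambda|\leq1$. For each fraction, split the three variables of the convolution into classes modulo $d$. It is enough to prove that
\begin{equation}\label{e:major}
 \int_{|\xi|\leq V/Q^2}\Bigl|\sum_xA'(x)e(x\xi)\Bigr|^2d\xi\ll L^2Q^{2-2\sigma}X_0
\end{equation}
for $A'=\one_{\mathcal S_1}*\one_{\mathcal S_2}*\varphi$, where $\mathcal S_i\subseteq\cQ_i$ and $\varphi$ is the restriction of $\Phi$ to a class modulo $d$. Indeed, the total loss is $O(V^{16})$, and $V^{16}Q^{-2\sigma}\leq1/V$.

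Let $P_i(t)=\sum_{p\in\mathcal S_i}p^{it}$ and $P_3(t)=\sum\varphi(x)x^{it}$. By Lemma~\ref{l:mellin}, the left side of \eqref{e:major} is
\[
 \ll\frac1{UQ^2}\int_{\mathbb R}|P_1P_2P_3(t)|^2\frac{dt}{1+(t/UV)^2}.
\]
By Theorem~\ref{t:standard}(i) on dyadic ranges, and \eqref{e:conv}, the range $|t|>UQ$ contributes
\[
 \ll(V/Q)^2\|A'\|^2\ll V^2L^2X_0 .
\]
For the same reasons, the $t$ with $|t|\leq UQ$ and $|P_1(t)|\leq Q^{1-\sigma}$ contribute
\[
 \ll\frac{Q^{2-2\sigma}}{UQ^2}\cdot UQ\,\|\one_{\mathcal S_2}*\varphi\|^2\ll L^2Q^{2-2\sigma}X_0 .
\]

Let $\cT$ be the remaining set of $t$, and put $k=\lceil3L/\log Q\rceil$. Theorem~\ref{t:standard}(i), applied to $P_1^k$, gives
\[
 \int_{-X^3}^{X^3}|P_1|^{2k}\ll(C_0Q)^k\,k!\,Q^k .
\]
So the measure of $\cT$ is at most $O((C_0kQ^{2\sigma})^k)\leq Q^{3\sigma k}\leq X^\eta$.

In $P_3$, insert the definition of $\Phi$ and write $x=sy-hD$, with $s\in\cW_J$ and $D\mid s$. Fix $s$, $D$, and the class of $y$ modulo $dW$. This expresses $P_3(t)$ as a combination of at most $N$ sums
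\[
 \sum_{y\in P}f(y)\,y^{it}\Bigl(1-\frac{hD}{sy}\Bigr)^{it},
\]
with coefficients of modulus at most $1$. Each $P$ is a progression of difference $dW\leq N$ on which $sy\asymp U$. For $|t|\leq UQ$, the last factor has derivative $O(N/y)$ in $y$. Partial summation, Minkowski's inequality and Lemma~\ref{l:sparse} give
\[
 \int_{\cT}|P_3|^2\ll N^{O(1)}Y^2\exp(-L^{1/6}).
\]
Since $|P_1P_2|\leq Q^2$ and $U\geq X_0/N$, the set $\cT$ contributes $O(X_0)$. This proves \eqref{e:major}.
\end{proof}

\subsection{Proof of the correlation estimate}

\begin{proof}[Proof of Proposition~\ref{p:corr}]
\emph{Dilation.}
Let $C(u,v)$ denote the inner sum in the proposition, and put
\[
 \mathcal B=\sum_{q\in\cQ}\sum_xG(x)\Phi(qx).
\]
A nonzero term of $\mathcal B$ has $x=Dvz$ and $qx+hD=Duy$, where $u,v\in\cW_I$ and $uy-vqz=h$. Here $D$ can be any element of $\cW_{J-I}$ coprime to $uv$. There are at least $\binom{\rho-2I}{J-I}$ such $D$. We can therefore choose $\omega$ so that
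\[
 \mathcal B=\frac1\Gamma\binom{\rho-2I}{J-I}\sum_{u,v}|C(u,v)| .
\]
Since $IJ=o(\rho)$, we have $\binom{\rho-2I}{J-I}\geq\frac12\binom{\rho-I}{J-I}$. Also $\binom\rho I\binom{\rho-I}{J-I}=\Gamma\binom\rho J$, and $\binom\rho I\leq H^I$. Hence
\begin{equation}\label{e:lift}
 \sum_{u,v}|C(u,v)|\leq2H^IYL^4\,\mathcal B/\mathsf M .
\end{equation}

\emph{Two applications of Cauchy--Schwarz.}
First,
\[
 \mathcal B^2\leq\frac{\mathsf M}{Q^2}\sum_{q,r\in\cQ}\sum_x\Phi(qx)\overline{\Phi(rx)} .
\]
Each $q$ shares a factor with at most $2Q$ labels $r$. The pairs with $(q,r)>1$ therefore contribute at most
\[
 2Q\sum_q\sum_x|\Phi(qx)|^2\leq2QL^2\mathsf M
\]
to the double sum. In the other terms put $n=rx$. By \eqref{e:dilate}, they equal
\[
 \sum_q\sum_nA_q(qn)\,\overline{S_hF(n)}=\sum_q\sum_n(S_{hq}^*A_q)(qn)\,\overline{F(n)} .
\]
A second application of Cauchy--Schwarz gives
\begin{equation}\label{e:CS}
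 \mathcal B^2\ll\frac{L^2\mathsf M^2}Q+\frac{\mathsf M^{3/2}}Q\,\Sigma^{1/2},
 \qquad \Sigma=\sum_{q\in\cQ}\sum_{x\equiv0\ (q)}|S_{hq}^*A_q(x)|^2 .
\end{equation}

\emph{Removing the divisibility.}
By \eqref{e:conv}, $\|A-A_q\|^2\leq2QL^2\mathsf M$. So Lemma~\ref{l:walk} gives
\[
 \Sigma\ll L\,\Gamma^{-1/4}Q^2\mathsf M+\sum_{q\in\cQ}\frac1q\|S_{hq}^*A\|^2 .
\]
Expand the last norm as a sum over $x\in\cV$ and $D,D'\mid x$ of the terms
\[
 \Gamma^{-2}A(x-hqD)\overline{A(x-hqD')},
\]
with coefficients of modulus at most $1$. The terms with $D=D'$ contribute at most $\|A\|^2/\Gamma\leq L^2Q^2\mathsf M/\Gamma$.

For the other terms, fix $D\neq D'$ and the classes modulo $W$ of the two prime factors of $q$. There are at most $W^4$ choices, and $q$ now runs over a set $\cQ'$ of the form \eqref{e:Q}. Put $x'=x-hqD'$ and $j=h(D'-D)$, so that $0<|j|\leq e^{2H}$. The conditions on $x$, and the coefficient, now depend only on $x'$ modulo $W$. By Cauchy--Schwarz and Lemma~\ref{l:shift}, these terms total at most
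\[
 W^4\|A\|\max_{j,\cQ'}\Bigl\|\sum_{q\in\cQ'}\frac1qA(\cdot+jq)\Bigr\|\ll W^4LQ^{2-c/2}X_0\ll Q^{2-c/3}\mathsf M .
\]
In the last step we used that $W$ and $X_0/\mathsf M$ are $e^{O(H)}$, while $Q=e^{H^2}$.

Thus $\Sigma\ll L\,\Gamma^{-1/4}Q^2\mathsf M$. By \eqref{e:CS}, $\mathcal B\ll L\,\Gamma^{-1/16}\mathsf M$. The proposition follows from \eqref{e:lift} and \eqref{e:sizes}.
\end{proof}

\section{Analysis of the weight}\label{s:weight}

\subsection{The Type II estimate}

\begin{proof}[Proof of Lemma~\ref{l:II}]
There are $O(L^2)$ dyadic ranges $M<m\leq2M$, $M'<l\leq2M'$ to consider, with
\[
 M,M'\geq R,\qquad n_0\ll MM'\ll En_0 .
\]
Fix one, and let $\mathcal S$ be its contribution. Let $\mu_M$ be the restriction of $\mu$ to the integers in $(M,2M]$ coprime to $W$.

We have $1\leq M/\Delta\leq\Pi$. By \eqref{e:split}, some subproduct $d_0$ of the $y_i$ satisfies
\[
 M/(\Delta L^2)\leq d_0\leq M/\Delta .
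\]
Write $w=w_1*w_2$, where $w_1$ counts the products of the corresponding primes $p_i$. Both factors are bounded by $E$. We write $an=dk$, where $d/a$ lies in the support of $w_1$ and $k$ in that of $w_2$. Then $d_0\leq d\leq Ed_0$ and $k\leq En_0/d_0$. Since $(d,b)=1$, the equation $ml-dk=b$ forces $(d,l)=1$.

Let $\psi$ be the continuous function that equals $1$ on $[d_0,Ed_0]$, vanishes outside $[d_0/2,2Ed_0]$, and is linear on the two remaining intervals. By Cauchy--Schwarz,
\[
 |\mathcal S|^2\leq E^{O(1)}d_0M'\,\mathcal D\leq E^{O(1)}\frac{n_0}\Delta\,\mathcal D,
 \qquad
 \mathcal D=\sum_{\substack{d,l\in\Z\\ (d,l)=1}}\psi(d)\Bigl|\sum_{ml-dk=b}\mu_M(m)w_2(k)\Bigr|^2 .
\]
It suffices to prove that $\mathcal D\leq E^{O(1)}n_0$.

Two solutions $(m,k)$ and $(m',k')$ for the same $(d,l)$ satisfy
\[
 m'=m+jd,\qquad k'=k+jl,\qquad |j|\leq2M/d_0\leq2\Delta L^2 .
\]
The terms with $j=0$ contribute at most
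\[
 E^2\sum_{|b|<n\leq2E^2n_0}\tau(n)\tau(n+b)\leq E^{O(1)}n_0 .
\]

For $j\neq0$ we have the determinant identity
\begin{equation}\label{e:det}
 mk'-m'k=jb .
\end{equation}
Conversely, suppose that \eqref{e:det} holds and that $d=(m'-m)/j$ and $l=(k'-k)/j$ are integers. Then $ml-dk=m'l-dk'=b$. In particular, $(d,l)=1$ if and only if $(d,l,b)=1$. So the contribution of $j$ is the sum of
\[
 \psi\Bigl(\frac{m'-m}j\Bigr)\mu_M(m)\mu_M(m')w_2(k)w_2(k')
\]
over the solutions of \eqref{e:det}, subject only to conditions on $m,m',k,k'$ modulo $|jb|$.

Cut $(M,2M]$ into $O(\Delta^4)$ intervals of length at most $M\Delta^{-4}$. When $m$ and $m'$ lie in fixed intervals, the factor $\psi$ is constant up to an error $O(L^2\Delta^{-3})$. Both $mk'$ and $m'k$ are at most $E^2\Delta n_0$. The second moment of $\tau$ therefore bounds the number of solutions of \eqref{e:det} by $E^{O(1)}\Delta n_0$. After summing over $j$, the total error is at most $E^{O(1)}n_0/\Delta$.

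Now write $k'=uk_1$ and $k=vq_1q_2k_2$. Here $u,v\in\cW_I$ and $q_1,q_2$ are the factors in the definition of $w$, and $k_1,k_2$ are the products of the remaining primes. Fix $j$, the two intervals, and the classes of $m,m',k_1,k_2,q_1,q_2$ modulo $|jb|$. There are $\Delta^{O(1)}$ choices. The remaining congruence conditions involve only $u$ and $v$. Equation \eqref{e:det} becomes
\[
 uy-vq_1q_2z=jb,\qquad y=mk_1,\quad z=m'k_2 .
\]

After dividing the weights of $k_1$ and $k_2$ by $E$, we may apply Proposition~\ref{p:corr}. We take $2M$ in place of $M$, and
\[
 h=jb,\qquad B=\frac{En_0}{H^Id_0},\qquad Y=2MB,\qquad \theta=\varepsilon/20 .
\]
Indeed, $k_1\leq B$ and $z\leq Y/Q^2$, and both are coprime to $W$. Also $B\geq M'X^{-o(1)}\geq X^\theta$, and $Y=X^{1+\varepsilon+o(1)}$. Since $H^IY\leq E^2\Delta n_0$, these sums total at most
\[
 \Delta^{O(1)}\Gamma^{-1/20}n_0\leq n_0 .
\]
This proves the bound for $\mathcal D$.
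\end{proof}

\subsection{The Type I estimate}

\begin{proof}[Proof of Lemma~\ref{l:I}]
Put $a'=an'$. Then $(a',b)=1$ and $a'b$ is even. Detecting the condition $(r,W)=1$ by the M\"obius function gives
\begin{equation}\label{e:sharp}
 \Lambda^\sharp(r)=\sum_{v,d}\mu(vd)\log(r/d)\one_{vd\mid r}-\sum_{v,d,l}\mu(vd)\Lambda(l)\one_{vdl\mid r},
\end{equation}
where $v\mid W$, $d,l\leq R$, and $(dl,W)=1$. All the moduli here are at most $WR^2\leq X^{\varepsilon/4}$.

Let $j\leq X^{\varepsilon/4}$. If $(j,a'b)>1$, then $j\nmid r$. Otherwise, orthogonality of characters gives
\[
 \EE\,\one_{j\mid r}=\frac1{\phi(j)}\sum_{q\mid j}c(q),\qquad
 c(q)=\sideset{}{^*}\sum_{\chi\bmod q}\chi(a')\overline\chi(-b)\bigl(\EE\,\chi(p_1)\bigr)^2 .
\]
Since $|\cP(X^\varepsilon)|\gg X^\varepsilon/L$, Theorem~\ref{t:standard}(iv) gives
\begin{equation}\label{e:cq}
 \sum_{q\leq X^{\varepsilon/4}}|c(q)|\ll1 .
\end{equation}
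We may replace $\log r$ in \eqref{e:sharp} by $\log a'+\log p_1+\log p_2$, with an error $o(1)$. The mean of $\one_{j\mid r}$ times this expression has an expansion of the same kind. Its coefficients $c'(q)$ satisfy $\sum|c'(q)|\ll L$.

Insert these expansions in \eqref{e:sharp}. We have
\[
 \sum_{j\leq X,\ q\mid j}\frac{\tau(j)^2}{\phi(j)}\ll L^{O(1)}q^{-1/2}.
\]
So there is an absolute constant $C_2$ such that the conductors $q>L^{C_2}$ contribute $o(1)$.

Fix $q\leq L^{C_2}$ coprime to $a'b$. Let $l\leq R$ be $1$ or a prime power coprime to $a'bW$, and consider
\[
 \sum_{\substack{v\mid W,\ (d,W)=1\\ (vd,a'b)=1,\ q\mid vdl}}\frac{\mu(vd)}{\phi(vdl)\,d^s}
 =\frac{\mathcal G_{q,l}(s)}{\zeta(1+s)} .
\]
The left side is an Euler product whose factor at each $p\nmid a'bqlW$ is $1-p^{-s}/(p-1)$. The integer $a'bqlW$ has $O(L)$ prime factors. It follows that $\mathcal G_{q,l}(s)$ is holomorphic and $O(L^{O(1)}/l)$ for $\Re s\geq-L^{-1/2}$. Perron's formula and the classical zero-free region for $\zeta$ now give two estimates, for every fixed $C$. At $s=0$, the sum over $d\leq R$ is $O_C(L^{-C}/l)$. For $l=1$, the same sum with the extra factor $-\log d$ is $\mathcal G_{q,1}(0)+O_C(L^{-C})$.

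Evaluating the Euler product gives $\mathcal G_{q,1}(0)=\mathfrak S\,\kappa(q)$, where
\[
 \mathfrak S=\prod_{p\mid a'b}\frac p{p-1}\prod_{p\nmid a'b}\Bigl(1-\frac1{(p-1)^2}\Bigr),
 \qquad \kappa(q)=\mu(q)\prod_{p\mid q}\frac1{p-2}.
\]
Since $a'b$ is even and $\sum_{p\mid n'}1/p\leq1$, we have $1\leq\mathfrak S\ll_{a,b}1$. Therefore
\[
 \EE\,\Lambda^\sharp(r)=\mathfrak S\sum_{\substack{q\leq L^{C_2}\\ (q,a'b)=1}}\kappa(q)c(q)+o(1).
\]

If $q$ has a prime factor above $z_0$, then $|\kappa(q)|\leq1/(z_0-2)$. By \eqref{e:cq}, these $q$ contribute $O(1/z_0)$, with a constant independent of $z_0$. For a prime $p\leq z_0$ not dividing $ab$, the sum of $\chi(a'p_1p_2)\overline\chi(-b)$ over the primitive characters modulo $p$ is $(p-1)\one_{p\mid r}-1$. The remaining $q$ therefore contribute
\[
 \mathfrak S\;\EE\prod_{\substack{p\leq z_0\\ p\nmid ab}}\Bigl(1-\frac{(p-1)\one_{p\mid r}-1}{p-2}\Bigr)
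 =\mathfrak S\;\EE\,\Theta(r)\geq\EE\,\Theta(r). \qedhere
\]
\end{proof}

\section{A density $1/4$ counterexample}\label{s:example}

In Theorem~\ref{t:norm} it is enough to exclude fixed prime divisors. The same is not true in Theorem~\ref{t:main}. Let $\cP$ be the set of primes congruent to $\pm1$ modulo $15$, so that $\underline d(\cP)=1/4$. At the elements $1$ and $29$ of $\langle\cP\rangle$, the polynomial $4n+1$ takes the coprime values $5$ and $117$. It thus has no fixed prime divisor on $\langle\cP\rangle$.

However, every $n\in\langle\cP\rangle$ is $\pm1$ modulo $15$. If $n\equiv1$, then $5\mid4n+1$, and if $n\equiv-1$, then $3\mid4n+1$. So the only prime value is $5$. Here admissibility holds for every prime modulus and fails for $q=15$.

\end{document}
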